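\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{Blow-up rates of the Ricci flow with Type I Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\alpha>1$ we construct a Ricci flow on a closed four-manifold whose Ricci curvature blows up like $(T-t)^{-1}$ and whose Riemann curvature blows up like $(T-t)^{-\alpha}$. After rescaling, it converges to a singular Einstein orbifold. We also prove a curvature estimate in dimension four, which these flows show to be sharp.
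\end{abstract}

\maketitle

\section{Introduction}

A Ricci flow on a manifold $M$ is a family of metrics $g(t)$ which solves Hamilton's equation \cite{H1}
\begin{equation}
\frac{\partial}{\partial t}g(t)=-2Ric(t).
\end{equation}
We write $Rm$, $Ric$ and $R$ for the Riemann, Ricci and scalar curvature. Our flows live on closed manifolds and on a finite time interval $[0,T)$. A curvature quantity is of \emph{Type I} if its norm is at most $C/(T-t)$. A singularity is of Type I if $Rm$ is, and of Type II otherwise.

Hamilton \cite{H1} proved that the flow extends past $T$ if $Rm$ is bounded, and N. \v{S}e\v{s}um \cite{Se} proved that a bound on $Ric$ suffices. B. Wang \cite{Wa} weakened the hypothesis to $\int_0^T\sup_M|Ric|\,dt<\infty$, and F. He \cite{He} weakened it to the continuity of $x\mapsto\int_0^T|Ric(x,t)|\,dt$. Two recent preprints show that a bound on $R$ suffices in dimension four \cite{O1} but not in high dimensions \cite{O2}.

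Thus the Ricci curvature, and in dimension four the scalar curvature, detects every singularity. One would like to know whether it also measures the singularity. At a singular time $\limsup(T-t)\sup_M|Ric|>0$, and a Type I bound on $Ric$ bounds $|Rm|$ by some power of $(T-t)^{-1}$ (\cite{Wa}, see also \cite{KMW}). The scale invariant form of the extension problem is therefore the following: \emph{if the Ricci curvature is of Type I, must the singularity be of Type I?} This is clear in dimensions two and three. It also holds for the K\"ahler--Ricci flow on complex surfaces, where all finite time singularities are of Type I \cite{CHM,CCHZ,XZ}. For the scalar curvature the answer is negative in high dimensions, already on Fano manifolds \cite{LTZ}.

In dimension four the question is tied to the shape of singularities. R. Bamler \cite{Ba} showed that the limits at the scale $\sqrt{T-t}$, called tangent flows, are shrinking solitons with at worst isolated orbifold points. We know of no earlier example in this dimension of a non-flat tangent flow which has such a point.

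Our main theorem answers the question in the negative, with an arbitrary exponent, and shows that these orbifolds do occur.

\begin{theorem}\label{main}
Let $M=2\CP^2\#5\overline{\CP}{}^2$. For every real number $\alpha>1$ there is a Ricci flow $g(t)$, $0\le t<T<\infty$, on $M$ with the following properties as $t\to T$.
\begin{enumerate}
\item[(i)] $(T-t)^\alpha\sup_M|Rm(t)|$ has a finite positive limit.
\item[(ii)] $(T-t)R(t)\to2$ uniformly. The largest and the smallest eigenvalue of $(T-t)Ric(t)$ on $M$ tend to $\alpha/2$ and $1-\alpha/2$ respectively.
\item[(iii)] $(M,(T-t)^{-1}g(t))$ converges to a compact Einstein orbifold with exactly one singular point, in the Gromov--Hausdorff sense and smoothly away from that point.
\end{enumerate}
\end{theorem}

\begin{remark}
Products with flat tori give flows with Type I Ricci curvature and property (i) in every dimension $n\ge4$. For $\alpha$ close to $1$, the flows of Theorem \ref{main} have positive and arbitrarily well pinched Ricci curvature near the time $T$.
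\end{remark}

\begin{remark}
On closed manifolds, Angenent, Isenberg and Knopf \cite{AIK} obtained the exponents $2-2/k$ for integers $k\ge3$. Arbitrarily large exponents were found in high dimensions in \cite{St,O2}, and H. Wu \cite{Wu} obtained a continuum of exponents on $\RR^n$. Theorem \ref{main} shows that the exponent is not quantized even on a fixed closed four-manifold. The bubble in our examples is the Eguchi--Hanson metric, which A. Appleton \cite{Ap} first showed to be a singularity model.
\end{remark}

The constant $\alpha/2$ in (ii) is the smallest one which allows the rate in (i). This follows from our second result, a quantitative extension theorem.

\begin{theorem}\label{upper}
Let $g(t)$, $0\le t<T<\infty$, be a Ricci flow on a closed four-manifold $M$. Suppose $Ric(t)\le k(t)g(t)$ for a continuous function $k\ge0$. Then there is a constant $C$ such that for all $t<T$
\begin{equation}\label{upperbound}
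\sup_M|Rm(t)|\le C\Big(\sup_{[0,t]}k+\exp\int_0^t2k(s)\,ds\Big).
\end{equation}
In particular, if $Ric\le\frac{\alpha}{2(T-t)}g$ with $\alpha\ge1$, then $|Rm|\le C(T-t)^{-\alpha}$.
\end{theorem}

\begin{remark}
Theorem \ref{main}, applied with exponents slightly less than $\alpha$, shows that the last exponent cannot be lowered for any $\alpha>1$. Thus in dimension four the bound $Ric\le c\,(T-t)^{-1}g$ forces a Type I bound on $Rm$ if and only if $c\le1/2$.
\end{remark}

As in \cite{Se,He}, the proof of Theorem \ref{upper} compares a blow-up limit with the metric at an earlier time. The contradiction comes from topology.

\begin{theorem}[Chow, Freedman, Shin and Zhang \cite{CFSZ}]\label{CFSZ}
A closed four-manifold contains only a bounded number of disjoint embedded copies of a given non-flat, Ricci-flat, asymptotically locally Euclidean (ALE) four-manifold.
\end{theorem}

Theorem \ref{main} is a consequence of two results. The first gives a condition, at a single point, under which an Einstein orbifold is reached in finite time. We normalize the curvature operator $\cR:\Lambda^2\to\Lambda^2$ to be the identity on the unit sphere.

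\begin{theorem}\label{glue}
Let $(X,g_o)$ be a compact connected four-dimensional orbifold with $Ric=\Lambda g_o$, $\Lambda>0$, whose only singular point $p$ has group $\{\pm1\}$. Suppose that the least eigenvalue of $\cR$ at $p$ is $-\beta<0$. Then there is a Ricci flow on a closed manifold which satisfies \textup{(i)--(iii)} with $\alpha=1+\beta/\Lambda$ and with limit $(X,2\Lambda g_o)$.

The manifold is obtained from $X$ by replacing $p$ with a two-sphere. This sphere has self-intersection $-2$ in a local orientation for which $-\beta$ has a self-dual eigenvector.
\end{theorem}

The closest earlier work is that of A. Deruelle and T. Ozuch \cite{DO}. Building on O. Biquard's obstruction to Einstein desingularization \cite{Bi}, they found that the parameter $\zeta\in\Lambda^+$ of an Eguchi--Hanson bubble evolves by $\dot\zeta=2\cR\zeta$ to leading order. They used this law to construct ancient flows coming out of spherical orbifolds, and immortal flows converging to orbifolds with $\Lambda<0$ and $\cR|_{\Lambda^+}<0$. Lemma \ref{error} below is a version of their law. Our analytic scheme, with a Liouville theorem, a blow-up argument and a Schauder fixed point, follows S. Brendle and N. Kapouleas \cite{BK}.

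A finite time singularity of this kind requires $\Lambda>0$. Then $\cR|_{\Lambda^+}$ has trace $\Lambda$ and is never negative definite, and $g_o$ may itself be linearly unstable. We choose the initial metric so as to suppress both kinds of instability. It remains to find orbifolds which satisfy the hypothesis. Quotients of $S^4$, $\CP^2$ and $S^2\times S^2$ do not, since they have $\cR\ge0$. The new idea is to use degenerating K\"ahler--Einstein surfaces, and to attach the bubble against the complex orientation.

\begin{theorem}\label{cubic}
For every $\beta>0$ there is a cubic surface $X\subset\CP^3$, whose only singularity is a node $p$, with a K\"ahler--Einstein orbifold metric such that $Ric=g$ and the least eigenvalue of $\cR$ at $p$ is $-\beta$.
\end{theorem}

Here a node is a singularity $\CC^2/\{\pm1\}$. The metrics are provided by the identification of the moduli space of K\"ahler--Einstein cubics with the GIT quotient. We use it in the following form; for the uniqueness see \cite{BBEGZ}.

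\begin{theorem}[Odaka, Spotti and Sun \cite{OSS}]\label{OSS}
Consider the cubic surfaces with at most nodes, together with $X_0=\{wxy+z^3=0\}$. Each has a K\"ahler--Einstein orbifold metric with $Ric=g$, unique up to the identity component of the automorphism group. If the equations of such surfaces converge to the equation of such a surface, then the metrics converge in the Gromov--Hausdorff sense, compatibly with the complex structures.
\end{theorem}

The cubics with at most nodes are GIT stable and have finite automorphism groups. The surface $X_0$ has three singular points, each of the form $\CC^2/\mathbb Z_3$ with $\mathbb Z_3\subset SU(2)$.

%---------------------------------------------------------------
\section{Proof of Theorem \ref{upper}}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $F(t)$ be the expression in parentheses in (\ref{upperbound}). It is nondecreasing and at least $1$. If (\ref{upperbound}) fails, there are points $(x_j,t_j)$ with
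\[
Q_j:=|Rm(x_j,t_j)|=\sup_{M\times[0,t_j]}|Rm|,\qquad Q_j/F(t_j)\to\infty .
\]
By the compactness theorem \cite{H2} and no local collapsing \cite{Pe}, a subsequence of $(M,Q_jg(t_j+t/Q_j),x_j)$ converges to a complete ancient flow whose final time slice $Y$ is not flat. We have $-C\le R\le4F(t_j)$ on $M\times[0,t_j]$. So the limit is scalar-flat, and it is Ricci-flat by the evolution equation of $R$. No local collapsing requires only an upper bound for $R$, hence $Y$ has Euclidean volume growth. By \cite[Corollary 8.86]{CN}, $Y$ is ALE. In particular it is diffeomorphic to the interior of a compact domain $\Omega\subset Y$.

The convergence gives embeddings of $\Omega$ in $M$ whose images have diameter at most $CQ_j^{-1/2}$ in $g(t_j)$. The upper bound on $Ric$ gives $g(0)\le F(t_j)g(t_j)$, so the diameters in $g(0)$ tend to zero. For large $j$ the image therefore lies in a coordinate ball, and $Y$ embeds in $\RR^4$. Then $S^4$ contains arbitrarily many disjoint copies of $Y$, contrary to Theorem \ref{CFSZ}.
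\end{proof}

%---------------------------------------------------------------
\section{Proof of Theorem \ref{glue}}

We will construct a solution of the normalized flow $\partial_\tau g=-2Ric+2\Lambda g$, for large $\tau$, with a bubble of size about $e^{-\beta\tau}$.

We begin with notation. Let $\Delta=\operatorname{tr}\nabla^2$, let $\Delta_L$ be the corresponding Lichnerowicz Laplacian, and let $\cB h=\operatorname{div}h-\frac12\nabla\operatorname{tr}h$. The linearization of the Ricci tensor is given by
\begin{equation}\label{lin}
-2Ric'_g(h)=\Delta_Lh-\cL_{\cB h}g .
\end{equation}
We write $(\cdot,\cdot)$ for $L^2$ inner products and $\delta$ for the Euclidean metric. Fix a smooth $\chi:\RR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

Scaling $g_o$ does not change $\beta/\Lambda$. So we may assume that normal coordinates at $p$ are defined on $\{|x|<6\}/\pm1$, and that $|g_o-\delta|\le1/100$ there. Extend $r=|x|$ from $\{r\le5\}$ to $X$, smoothly and with $r>5$ elsewhere. The metric is even in $x$, so
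\begin{equation}\label{H}
g_o=\delta+H+O(r^4),\qquad H_{ij}=-\tfrac13R_{ikjl}(p)x^kx^l .
\end{equation}
The Einstein equation gives, with respect to $\delta$,
\begin{equation}\label{H2}
Ric'_\delta(H)=\Lambda\delta,\qquad \cB H=\tfrac23\Lambda\, r\partial_r .
\end{equation}

Identify $\RR^4$ with the quaternions. Let $I_1,I_2,I_3$ be left multiplication by $i,j,k$, and put $e_0=\partial_r$ and $e_j=I_je_0$. The forms $\omega_j=\delta(I_j\cdot,\cdot)$ span $\Lambda^+$. Since $g_o$ is Einstein, $\cR$ preserves $\Lambda^\pm$ and has trace $\Lambda$ on each. We choose the coordinates, including their orientation, so that at $p$
\[
\cR\omega_j=\mu_j\omega_j,\qquad \mu_1=-\beta\le\mu_2,\mu_3 .
\]

Let $N$ be the minimal resolution of $(\RR^4,I_1)/\pm1$. For $\ep>0$ put $\rho=(r^4+\ep^4)^{1/4}$ and
\[
\theta^0=\frac r\rho e^0,\quad\theta^1=\frac r\rho e^1,\quad\theta^2=\frac\rho re^2,\quad\theta^3=\frac\rho re^3 .
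\]
The Eguchi--Hanson metric $\gamma=\gamma_\ep=\sum\theta^i\otimes\theta^i$ is smooth and Ricci-flat on $N$. It has the Euclidean volume form, and $\gamma=\delta+O(\ep^4r^{-4})$ for $r\ge\ep$. The dilation $x\mapsto\ep x$ is smooth on $N$ and pulls $\gamma_\ep$ back to $\ep^2\gamma_1$. Writing $u\odot v=u\otimes v+v\otimes u$, let
\begin{align*}
o_1&=\rho^{-4}(-\theta^0\otimes\theta^0-\theta^1\otimes\theta^1+\theta^2\otimes\theta^2+\theta^3\otimes\theta^3),\\
o_2&=\rho^{-4}(-\theta^0\odot\theta^3-\theta^1\odot\theta^2),\qquad
o_3=\rho^{-4}(\theta^0\odot\theta^2-\theta^1\odot\theta^3).
\end{align*}
These are the compositions of the three parallel complex structures with the harmonic form $\rho^{-4}(\theta^0\wedge\theta^1-\theta^2\wedge\theta^3)$. We use the following known facts \cite{Bi,BK}: the $o_i$ are smooth, trace-free and divergence-free, they span the $L^2$ kernel of $\Delta_L$, and $\Delta_L\le0$ on $(N,\gamma)$. Since $\RP^3$ has volume $\pi^2$,
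\begin{equation}\label{oi}
(o_i,o_j)=\pi^2\ep^{-4}\delta_{ij},\qquad \ep\,\partial_\ep\gamma_\ep=2\ep^4o_1 .
\end{equation}

\begin{lemma}\label{liouville}
Let $\ep=1$ and $1<\sigma<2$. Suppose that a symmetric two-tensor $h$ on $N\times(-\infty,0]$ satisfies $|h|\le C\rho^{-\sigma}$ and
\[
\partial_sh=\Delta_Lh-\sum_i(h,o_i)o_i .
\]
Then $h=0$.
\end{lemma}

\begin{proof}
The functions $b_i=(h,o_i)$ are bounded and satisfy $b_i'=-\pi^2b_i$ on $(-\infty,0]$. So they vanish, and interior estimates give $|\nabla^mh|\le C_m\rho^{-\sigma-m}$. Put $u=\partial_sh=\Delta_Lh$. Since $\sigma>1$, the function $(h,\Delta_Lh)$ is bounded, and we may integrate by parts to get
\[
\frac d{ds}(h,\Delta_Lh)=2(u,u),\qquad\frac d{ds}(u,u)=2(u,\Delta_Lu)\le0 .
\]
Thus $(u,u)$ is nonincreasing and integrable on $(-\infty,0]$, which forces $\Delta_Lh=0$.

The trace and the divergence of $h$ are now harmonic and decay at infinity, so they vanish. On the end the components of $h$ satisfy $\Delta_\delta h=O(r^{-6-\sigma})$. Hence $h=c\,r^{-2}+O(r^{-3})$, with the corresponding bound for the derivatives, where $c$ is a constant matrix. The equation $\operatorname{div}h=0$ gives $c=0$. So $h$ lies in the $L^2$ kernel of $\Delta_L$, and it is orthogonal to that kernel.
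\end{proof}

We now define the approximate solutions. Let $M$ be obtained from $X$ by replacing $\{r<5\}$ with the corresponding subset of $N$. Let $\tau_0$ be large and put $\lambda(\tau)=e^{-\beta\tau}$. We call a path $a:[\tau_0,\infty)\to\RR^3$ \emph{admissible} if
\[
\|a\|_{C^{1,1/4}[\tau,\tau+1]}\le\lambda(\tau)\quad\text{for all }\tau\ge\tau_0 .
\]
All constants below are independent of $\tau_0$ and of the admissible path. Set
\[
\ep=\lambda e^{a_1},\qquad A=\exp(a_2I_3-a_3I_2),\qquad\Phi(x)=\exp\big(\chi(r/2)(a_2I_3-a_3I_2)\big)x .
\]
Extend $\Phi$ by the identity to a diffeomorphism of $X$, and let $g_a=\Phi^*g_o$. Then $\partial_\tau g_a=\cL_Vg_a$ with $V=(d\Phi)^{-1}\partial_\tau\Phi$. On $\{r\le2\}$ we have $g_a=A^*g_o$ and
\begin{equation}\label{v}
V=A^{-1}\dot Ax=\sum_jv_jI_jx,\qquad v=(0,-\dot a_3,\dot a_2)+O(|a||\dot a|).
\end{equation}
Define a vector field $\bar V=(1-\chi(r/\ep))V$ and a metric $\bar g$ on $M$ by
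\[
\bar g=\begin{cases}\gamma_\ep+(1-\chi(r/\ep))(g_a-\delta),&r\le1,\\
g_a+\chi(r)(\gamma_\ep-\delta),&r\ge2\ep .\end{cases}
\]
The two formulas agree on the overlap. Operators and inner products on $M$ refer to $\bar g$. Put
\[
E=-2Ric(\bar g)+2\Lambda\bar g+\cL_{\bar V}\bar g-\partial_\tau\bar g,\qquad z_i=\chi(r)o_i .
\]

The metric $\bar g$ has bounded geometry at the scale $\rho=\rho(x,\tau)$ around each point. Fix a small $c>0$. For a tensor $u$ and $m=0,2$, let $|u|_m(x,\tau)$ be its parabolic $C^{m+1/2,\,m/2+1/4}$ norm on
\[
B(x,c\rho)\times\big([\tau-\rho^2,\tau]\cap[\tau_0,\infty)\big).
\]
Here $|u|$ is measured by $\bar g$, while derivatives and difference quotients are taken with $\rho$ as the unit of length and $\rho^2$ as the unit of time. We define these norms, and all weights in them, using the path $a=0$. Other admissible paths give uniformly equivalent norms.

From now on $u=O(w)$ means $|u|_0\le Cw$. For tensors defined explicitly in terms of $a$, the pointwise bounds below persist after applying $\rho\nabla$, $\ep\partial_\ep$ and $\partial_a$, and $\dot a$ enters affinely. So for them the H\"older bounds follow from admissibility.

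We call a function of $\tau$ \emph{negligible} if its $C^{1/4}[\tau,\tau+1]$ norm is at most $C\lambda(\tau)^{3/2}$ for all $\tau\geq\tau_0$. If $u=O(\ep^m\rho^{-l})$, then the $C^{1/4}$ norm of $u(x,\cdot)$ on a time interval of bounded length is at most $C\ep^{m-1/2}\rho^{-l}$, because $\rho\ge\ep$. Also $\int_M\rho^{-l}\le C\ep^{4-l}$ for $l>4$. Therefore
\begin{equation}\label{negl}
\int_MO(\ep^m\rho^{-l})\,d\mu\quad\text{is negligible if }l>4\text{ and }m\ge l-2 .
\end{equation}

\begin{lemma}\label{error}
We have $E=O(\ep^4\rho^{-4})$. For $i=1,2,3$ the function
\[
\frac1{2\pi^2}(E,z_i)+\dot a_i-2(\mu_i-\mu_1)a_i
\]
is negligible.
\end{lemma}

\begin{proof}
Put $H_a=A^*H$ and $K=(1-\chi(r/\ep))H_a$. On all of $N$, with $V$ given by (\ref{v}), define
\[
E_0=-2Ric'_\gamma(K)+2\Lambda\gamma+\cL_{\bar V}\gamma-\partial_\tau\gamma .
\]
We first show that
\begin{equation}\label{E0}
E_0=O(\ep^4\rho^{-4})\ \text{ on }N,\qquad E-E_0=O(\ep^4\rho^{-2})\ \text{ on }\{r\le1\}.
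\end{equation}
On $\{r\le2\ep\}$ this follows from $\bar g=\gamma+K+O(\ep^4)$ and $K=O(\ep^2)$. On $\{r\ge2\ep\}$ put $k=\chi(r)(\gamma-\delta)$. Since $g_a$ is Einstein and $\partial_\tau g_a=\cL_Vg_a$,
\begin{equation}\label{Eout}
E=-2\big(Ric(g_a+k)-Ric(g_a)\big)+2\Lambda k+\cL_Vk-\partial_\tau k .
\end{equation}
In particular $E=O(\ep^4)$ on $\{r\ge1\}$. For $2\ep\le r\le1$ write $g_a=\delta+l$. As $\delta$ and $\delta+k$ are Ricci-flat,
\begin{align*}
Ric(g_a+k)-Ric(g_a)&=\int_0^1\!\!\int_0^1Ric''_{\delta+sk+s'l}(k,l)\,ds\,ds',\\
Ric'_\gamma(H_a)-\Lambda\delta&=\int_0^1Ric''_{\delta+sk}(k,H_a)\,ds,
\end{align*}
where we used (\ref{H2}) in the second line. We have $k=O(\ep^4r^{-4})$, $l=O(r^2)$ and $l-H_a=O(r^4)$. So both lines are $O(\ep^4r^{-4})$, and they differ by $O(\ep^4r^{-2})$. The second identity and its bound hold for all $r\ge2\ep$ on $N$, with $\gamma-\delta$ in place of $k$. Together with (\ref{Eout}) and $\cL_V\delta=0$, this proves (\ref{E0}) and the first assertion.

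On $\{r\le1\}$ we have $\bar g-\gamma=O(\rho^2)$. By (\ref{E0}) and (\ref{negl}), $(E,z_i)$ differs by a negligible function from
\[
J_i=\int_N\langle E_0,o_i\rangle_\gamma\,d\mu_\gamma .
\]
To compute $J_i$, insert (\ref{lin}) and integrate by parts on $\{r\le r_0\}$. Since $o_i$ is trace-free, divergence-free and in the kernel of $\Delta_L$, the first three terms of $E_0$ contribute only the boundary integral of
\[
\langle\nabla_nK,o_i\rangle-\langle K,\nabla_no_i\rangle+2o_i(\bar V-\cB K,n),
\]
where $n$ is the outer normal. Let $\hat o_i$ be given by the formula for $\rho^4o_i$ with $e^j$ in place of $\theta^j$, so that $o_i$ is asymptotic to $r^{-4}\hat o_i$. Letting $r_0\to\infty$ and using (\ref{H2}) and (\ref{oi}), we get an integral over the unit link:
\begin{equation}\label{Ji}
J_i=\int_{\RP^3}\Big(6\langle H_a,\hat o_i\rangle-\tfrac43\Lambda\,\hat o_i(e_0,e_0)+2\hat o_i(V,e_0)\Big)-2\pi^2\frac{\dot\ep}\ep\delta_{i1}.
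\end{equation}

Let $m_{jk}=\frac12\langle\cR A_*\omega_j,A_*\omega_k\rangle$. This is the matrix of the curvature operator of $g_a$ on $\Lambda^+$ at $p$. On the link $H_a(e_0,\cdot)=0$, and $-3H_a(e_j,e_k)$ is the matrix element of that curvature operator between $e^0\wedge e^j$ and $e^0\wedge e^k$. Now $e^0\wedge e^j=\frac12(\omega_j+\omega_j^-(x))$, where the frame $\omega^-_j(x)$ of $\Lambda^-$ runs uniformly through an $SO(3)$ orbit as $x$ varies. Hence the mean of $6H_a(e_j,e_k)$ is $-m_{jk}-\frac\Lambda3\delta_{jk}$. Since $\sum m_{jj}=\Lambda$, the mean of $6\langle H_a,\hat o_i\rangle$ is $2m_{1i}-\frac43\Lambda\delta_{i1}$. Also $\hat o_i(e_0,e_0)=-\delta_{i1}$. So (\ref{Ji}) becomes
\[
J_1=2\pi^2(m_{11}-\dot\ep/\ep),\qquad J_2=2\pi^2(m_{12}-v_3),\qquad J_3=2\pi^2(m_{13}+v_2).
\]
Up to terms quadratic in $a$, we have $A_*\omega_1=\omega_1+2a_2\omega_2+2a_3\omega_3$ and $A_*\omega_i=\omega_i-2a_i\omega_1$ for $i=2,3$. To the same order $m_{1i}=\mu_1\delta_{i1}+2(\mu_i-\mu_1)a_i$. Terms quadratic in $(a,\dot a)$ are negligible. The lemma now follows from (\ref{v}) and $\dot\ep/\ep=\mu_1+\dot a_1$.
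\end{proof}

Next we solve the linear problem. The operator $L_o=\Delta_L+2\Lambda$ of the orbifold $(X,g_o)$ has discrete spectrum, bounded above. Fix $\sigma\in(1,3/2)$ such that $-\nu$ is not an eigenvalue, where $\nu=(2+\sigma)\beta$. Let $U$ be the finite dimensional sum of the eigenspaces with eigenvalue greater than $-\nu$. Put $\psi=1-\chi(r/2)$. The elements of $\psi U$ vanish on $\{r\le2\}$, and we regard them as tensors on $M$. Einstein metrics and their eigentensors are real analytic, so $\dim\psi U=\dim U$. Define
\begin{gather*}
L=\Delta_L+2\Lambda,\qquad Ph=\partial_\tau h-Lh+\ep^2\sum_i(h,z_i)z_i,\\
\|h\|_2=\sup\lambda^{-2-\sigma}\rho^\sigma|h|_2,\qquad\|f\|_0=\sup\lambda^{-2-\sigma}\rho^{\sigma+2}|f|_0 .
\end{gather*}

\begin{lemma}\label{linear}
Let $\tau_0$ be large and $a$ admissible. For each $f$ on $M\times[\tau_0,\infty)$ with $\|f\|_0<\infty$ there is a unique $h$ with $\|h\|_2<\infty$, $Ph=f$ and $h(\tau_0)\in\psi U$. It satisfies $\|h\|_2\le C_0\|f\|_0$, where $C_0$ is independent of $\tau_0$ and $a$.
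\end{lemma}

\begin{proof}
We first prove the estimate for solutions of finite norm on $[\tau_0,\tau_1]$ with $h(\tau_0)\in\psi U$, uniformly in $\tau_1\in[\tau_0+1,\infty]$. If $\tau_1<\infty$ we also require
\begin{equation}\label{terminal}
\int_{\{r\ge\lambda(\tau_1)\}}\langle h(\tau_1),u\rangle_{g_o}\,d\mu_{g_o}=0\quad\text{for all }u\in U .
\end{equation}

Suppose $|h|_0\le w\rho^{-\sigma}$, where $w$ is a multiple of $\lambda^{2+\sigma}$. Then $|(h,z_i)|\le Cw\ep^{-\sigma}$, and the local $C^{1/4}$ seminorm of $(h,z_i)$ is at most $Cw\ep^{-\sigma-1/2}$. Hence
\begin{equation}\label{nonlocal}
|\ep^2(h,z_i)z_i|_0\le Cw(\ep/\rho)^{3/2-\sigma}\rho^{-\sigma-2}.
\end{equation}
All norms on $\psi U$ are equivalent. So the Schauder estimates at scale $\rho$, up to the initial time, together with (\ref{nonlocal}) and interpolation give
\[
\|h\|_2\le C(\|f\|_0+S(h)),\qquad S(h)=\sup\lambda^{-2-\sigma}\rho^\sigma|h| .
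\]
If the estimate fails, there is therefore a sequence of such problems with $\tau_0\to\infty$, $S(h_j)=1$, $\|h_j\|_2\le C$ and $\|f_j\|_0\to0$. Choose points $(x_j,\tau_j')$ at which $\lambda^{-2-\sigma}\rho^\sigma|h_j|\ge1/2$. Let $\rho_j$ and $\ep_j$ be the values of $\rho$ and $\ep$ there, and divide $h_j$ by $|h_j(x_j,\tau_j')|$. When we rescale the metric, we rescale $h_j$ by the same factor, so that $|h_j|$ is unchanged. We take $\tau_j'$ as the origin of time. Along a subsequence one of three cases occurs. In each case the $h_j$ converge locally in $C^{2,1}$ to a limit $h$ with $h(\cdot,0)\neq0$.

\emph{Case 1: $\rho_j/\ep_j$ is bounded.} Rescale parabolically by $\ep_j$. The limit is defined on $(N,\gamma_1)$ and satisfies $|h|\le C\rho^{-\sigma}$. It solves the equation of Lemma \ref{liouville}, the nonlocal term converging by dominated convergence. If the rescaled initial times stay bounded, then $h$ vanishes at the limiting initial time, and we extend it by zero to an ancient solution. Lemma \ref{liouville} gives $h=0$.

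\emph{Case 2: $\rho_j/\ep_j\to\infty$ and $\rho_j\to0$.} Rescale by $\rho_j$. The nonlocal term disappears by (\ref{nonlocal}). After lifting, and extending by zero if necessary, we get a solution of the heat equation on $(\RR^4\setminus\{0\})\times(-\infty,0]$ with $|h|\le Cr^{-\sigma}$. Since $\sigma<2$, it is a distributional solution across the origin. The mean value inequality on cylinders of radius $r_0\to\infty$ gives $|h(x,0)|\le Cr_0^{-\sigma}\to0$.

\emph{Case 3: $\rho_j$ is bounded below.} The limit solves $\partial_sh=L_oh$ on $(X\setminus\{p\})\times J$, where $J$ is a closed interval containing $0$, and $|h|\le Ce^{-\nu s}r^{-\sigma}$. Again the equation holds across $p$, and $h(s)\in L^2$. The component of $h$ in the eigenspace of an eigenvalue $\kappa$ is $e^{\kappa s}$ times a fixed tensor.

The components with $\kappa>-\nu$ vanish. This follows from the growth bound if $J$ is unbounded above, and from (\ref{terminal}) otherwise. If $J$ is unbounded below, the growth bound also kills the components with $\kappa<-\nu$. If $J$ is bounded below, the initial value of $h$ is $\psi u$ for some $u\in U$, and it is orthogonal to $U$. Then $\int\psi|u|^2=0$, so the initial value vanishes. In either event $h=0$.

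These contradictions prove the estimate, and uniqueness follows from the case $\tau_1=\infty$.

For existence, let $\tau_1<\infty$. The initial value problem for $P$ is uniquely solvable, since the nonlocal term is a bounded perturbation of order zero. Consider the map $\psi U\to U^*$ which sends an initial value to the functional in (\ref{terminal}), evaluated on the solution of $Ph=0$. By the estimate it is injective, hence bijective. So $Ph=f$ has a solution with $h(\tau_0)\in\psi U$ which satisfies (\ref{terminal}). We let $\tau_1\to\infty$ and pass to a subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{glue}]
\emph{Step 1: the equation.} We look for a solution $g=\bar g+h$ of
\begin{equation}\label{deturck}
\partial_\tau g=-2Ric(g)+2\Lambda g+\cL_{W+\bar V}g,\qquad W^k=g^{ij}(\Gamma^k_{ij}-\bar\Gamma^k_{ij}).
\end{equation}
By the usual Ricci--DeTurck computation, this is equivalent to
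\begin{equation}\label{heq}
\partial_\tau h-Lh=E+Q(h).
\end{equation}
Here $Q(h)$ is the sum of $\cL_{\bar V}h$ and of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $Rm(\bar g)*h*h$, whose coefficients depend smoothly on $h$.

Since $\sigma<2$, Lemma \ref{error} gives $\|E\|_0\le C_1$. Put $D=C_0(C_1+1)$, and suppose $\|h\|_2\le D$. Then $|h|_2\le C\ep^2$ and $\bar V=O(\ep\rho)$, so
\begin{equation}\label{Q}
Q(h)=O(\ep^{4+\sigma}\rho^{-\sigma-2})+O(\ep^{3+\sigma}\rho^{-\sigma}).
\end{equation}
In particular $\|Q(h)\|_0\le C\lambda(\tau_0)\le1$ for large $\tau_0$. Since $L$ is self-adjoint,
\begin{equation}\label{bi}
\frac d{d\tau}(h,z_i)=(\partial_\tau h-Lh,z_i)+(h,y_i),\qquad y_i=Lz_i+\partial_\tau z_i+\partial_\tau\bar g*z_i .
\end{equation}
We have $y_i=O(\rho^{-4})$. For the term $Lz_i$ this holds because $\bar g-\gamma=O(\rho^2)$ on the support of $z_i$, and $o_i$ is in the kernel of the Lichnerowicz Laplacian of $\gamma$. By (\ref{negl}) and (\ref{Q}), the functions $(Q(h),z_i)$ and $(h,y_i)$ are negligible. By Lemma \ref{error}, so is
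\[
\eta_i=\dot a_i-2(\mu_i-\mu_1)a_i+\frac1{2\pi^2}\big[(E+Q(h),z_i)+(h,y_i)\big].
\]

\emph{Step 2: the fixed point.} Let $\mathcal K$ be the set of pairs $(h,a)$ with $\|h\|_2\le D$ and $a$ admissible. It is convex, and it is compact in $C^{2,1}_{loc}\times C^1_{loc}$ by the Arzel\`a--Ascoli theorem. Given $(h,a)\in\mathcal K$, let $\tilde h$ be the solution of $P\tilde h=E+Q(h)$ from Lemma \ref{linear}, and let
\[
\tilde a_i(\tau)=-\int_\tau^\infty e^{-2(\mu_i-\mu_1)(s-\tau)}\eta_i(s)\,ds .
\]
Then $\|\tilde h\|_2\le D$ and $\dot{\tilde a}_i-2(\mu_i-\mu_1)\tilde a_i=\eta_i$. Since $\mu_i\ge\mu_1$, we have $\|\tilde a\|_{C^{1,1/4}[\tau,\tau+1]}\le C\lambda(\tau)^{3/2}$. So $\tilde a$ is admissible if $\tau_0$ is large, and $(h,a)\mapsto(\tilde h,\tilde a)$ maps $\mathcal K$ to itself.

This map is continuous. Indeed, along a convergent sequence in $\mathcal K$ the coefficients and the right hand sides converge locally uniformly. Then $\tilde a$ converges by dominated convergence, and $\tilde h$ converges by compactness and the uniqueness in Lemma \ref{linear}. The Schauder--Tychonoff theorem gives a fixed point $(h,a)$.

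At the fixed point the square bracket in the definition of $\eta_i$ vanishes. By (\ref{bi}), the functions $b_i=(h,z_i)$ then satisfy
\[
\dot b_i=-\ep^2\sum_j(z_i,z_j)b_j .
\]
Also $b_i(\tau_0)=0$, because $\psi z_i=0$. Hence $b_i\equiv0$, and $h$ solves (\ref{heq}).

\emph{Step 3: the curvature.} Differentiating (\ref{heq}) in space and applying interior estimates, we get
\begin{equation}\label{hest}
|\nabla^mh|\le C_m\ep^{2+\sigma}\rho^{-\sigma-m}\quad\text{for }\tau\ge\tau_0+1\text{ and all }m .
\end{equation}
So $g\to g_o$ smoothly on compact subsets of $X\setminus\{p\}$. The set $\{r\le r_0\}$ has diameter at most $C(r_0+\ep)$, so the convergence also holds in the Gromov--Hausdorff sense. Moreover $|Rm(g)|-|Rm(\gamma_\ep)|$ is bounded on $\{r\le1\}$, and $|Rm(g)|$ is bounded elsewhere. Therefore
\begin{equation}\label{rmlimit}
e^{-2\beta\tau}\sup_M|Rm(g)|\longrightarrow\sup_N|Rm(\gamma_1)|>0 .
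\end{equation}

We claim that
\begin{equation}\label{riclimit}
\sup_M|Ric(g)-\Lambda g-\beta\ep^4z_1|\longrightarrow0 .
\end{equation}
We have $\cL_{\bar V}g=O(\lambda)$, and $\partial_\tau\bar g=-2\beta\ep^4z_1+O(\lambda)$ by (\ref{oi}). By (\ref{deturck}) it is thus enough to show that $\partial_\tau h$ and $\cL_Wg$ tend to zero uniformly. Both are bounded by $C(\ep/\rho)^{2+\sigma}$, so we need only consider regions where $\rho/\ep$ is bounded.

Take any sequence of times tending to infinity. Rescale as in Case 1 above, and then divide $h$ by the value of $\ep^2$ at these times. A subsequence converges locally in $C^{2,1}$ to a tensor $\hat h$ on $N\times\RR$ with $|\hat h|_2\le C\rho^{-\sigma}$ and $(\hat h,o_i)=0$. By (\ref{E0}) and (\ref{Q}),
\[
\partial_s\hat h=\Delta_L\hat h+\hat E,\qquad\hat E=-2Ric'_{\gamma_1}\big((1-\chi(r))H\big)+2\Lambda\gamma_1+2\beta o_1 .
\]
Lemma \ref{liouville}, applied to the difference of two time translates, shows that $\hat h$ is independent of $s$. The linearized Bianchi identity gives $\cB\hat E=0$. So $\cB\hat h$ is a harmonic vector field which decays at infinity, and it vanishes. Since $\partial_\tau h$ and $\cL_Wg$ converge to $\partial_s\hat h$ and $\cL_{\cB\hat h}\gamma_1$, this proves (\ref{riclimit}).

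The tensor $\ep^4o_1$ has eigenvalues $\pm\ep^4\rho^{-4}$, each twice. It follows that $R(g)\to4\Lambda$ uniformly, and that the extreme eigenvalues of $Ric(g)$ on $M$ tend to $\Lambda\pm\beta$.

\emph{Step 4: the Ricci flow.} For $\tau\ge\tau_0+1$, the vector field $W+\bar V$ and all its spatial derivatives are continuous. Let $\varphi_\tau$ be the flow of $-(W+\bar V)$. Then $\varphi_\tau^*g$ solves the normalized flow. It is smooth in space, and hence also in time. Define $t$ by
\[
T-t=\frac{e^{-2\Lambda\tau}}{2\Lambda},
\]
where $T$ is chosen so that $t=0$ at $\tau=\tau_0+1$. Then $e^{-2\Lambda\tau}\varphi_\tau^*g$ is a Ricci flow on $[0,T)$. By (\ref{rmlimit}) it satisfies (i) with $\alpha=1+\beta/\Lambda$. Property (ii) follows from Step 3, since $(\Lambda+\beta)/(2\Lambda)=\alpha/2$ and $(\Lambda-\beta)/(2\Lambda)=1-\alpha/2$. Property (iii) follows from $g\to g_o$.
\end{proof}

%---------------------------------------------------------------
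\section{Proof of Theorem \ref{cubic}}

All cubics in this section carry the metrics of Theorem \ref{OSS}. For a pointed four-dimensional orbifold, let $v(s)$ be the volume of the ball of radius $s$ about the base point, divided by $\pi^2s^4/2$. When $Ric\ge0$, this function is continuous and nonincreasing. Its limit $v(0+)$ is the reciprocal of the order of the group at the base point.

We use the compactness theory of Einstein four-manifolds \cite{An1,BKN,Ti,Bd} in the following form. Let $(X_j,g_j,p_j)$ be pointed cubics with at most nodes, and let $s_j\to0$. Then a subsequence of $(X_j,s_j^{-2}g_j,p_j)$ converges to a complete Ricci-flat K\"ahler orbifold $(Y,q)$ with finitely many singular points. It has one end, on which the metric is $\delta+O(r^{-4})$, with derivatives, in coordinates modelled on some $\RR^4/\Gamma$. Volumes of balls converge, and the metrics and complex structures converge smoothly on the regular part of $Y$.

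The references apply to smooth cubics, which have fixed volume, bounded diameter and bounded $\int|Rm|^2$. By Theorem \ref{OSS} a nodal cubic is a limit of smooth ones, so a diagonal argument gives the same description of $Y$ in general. Smooth convergence at regular points follows from volume convergence \cite{CC} and Anderson's regularity theorem \cite{An2}.

If $v$ is constant on such a limit $Y$, then $Y$ is a flat cone with vertex $q$, by the rigidity in volume comparison. Arguing by contradiction, we obtain the following statement for $m=2,3$ and any prescribed degree of closeness.
\begin{enumerate}
\item[(A)] There is $\eta>0$ with this property. If $s\le\eta$ and $|v-1/m|\le\eta$ on $[\eta s,s/\eta]$ for a pointed cubic with at most nodes, then its ball of radius $5s$ is close, after scaling, to the corresponding ball in a cone $\CC^2/\Gamma$ with $|\Gamma|=m$. The closeness is smooth and orientation preserving on the annulus between the radii $s/2$ and $4s$.
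\end{enumerate}

\begin{lemma}\label{node}
Let $p_j$ be a node of $X_j$. Suppose $(X_j,s_j^{-2}g_j,p_j)\to(Y,q)$, where $s_j=1$ or $s_j\to0$, and suppose $q$ has group $\{\pm1\}$. Then the eigenvalues of the curvature operator of $s_j^{-2}g_j$ at $p_j$ converge to those of $Y$ at $q$.
\end{lemma}

\begin{proof}
We work with the rescaled metrics. Fix a small $\eta$ as in (A). By volume convergence there is $\varrho\in(0,1)$ such that $1/2-\eta\le v_j\le1/2$ on $(0,\varrho]$ for large $j$. So (A) applies at every radius at most $\eta\varrho$. The distance from $p_j$ then has no critical points in the punctured ball of radius $\eta\varrho$, which is therefore homeomorphic to $\RP^3\times(0,1)$.

Hence the ball has a double cover, branched only at $p_j$, which is a smooth Einstein manifold. Its volume ratio is at least $1-2\eta$. By \cite{An2}, the harmonic radius at its center is bounded below independently of $j$. So a subsequence of the covers converges smoothly and equivariantly on a ball of fixed radius. The limit is an orbifold chart at $q$, and the lemma follows.
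\end{proof}

The next lemma is the source of the negative eigenvalue. The Killing field in its proof is the one from the Gibbons--Hawking ansatz \cite{GH}. We construct it directly, so that no classification of ALE orbifolds is needed.

\begin{lemma}\label{nonzero}
Let $Y$ be a Ricci-flat K\"ahler ALE orbifold as above, whose group $\Gamma$ at infinity is a cyclic subgroup of $SU(2)$. Let $q$ be a singular point about which $v$ is not constant. Then $Rm(q)\ne0$.
\end{lemma}

\begin{proof}
We use two standard facts about the rough Laplacian on $Y$, acting on a tensor bundle or a parallel subbundle. A harmonic section which tends to zero at infinity vanishes. A section $u$ on the end with $\Delta u=O(r^{-4})$ agrees with a global harmonic section up to an error $O(r^{-1})$, with derivatives. The first is the maximum principle. The second follows by solving Dirichlet problems on an exhaustion, using Kato's inequality and the decay of the scalar Green's function.

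The bundle $\Lambda^+$ is flat, since $Y$ is Ricci-flat and K\"ahler. The three standard self-dual forms $\omega_i^0$ of $\RR^4$ are $\Gamma$-invariant. Project them to $\Lambda^+$ on the end, and correct them to harmonic sections $\omega_i$. Since $\Lambda^+$ is flat and $Ric=0$, each $\nabla\omega_i$ is harmonic. It decays, so it vanishes. Thus the $\omega_i$ define a hyperk\"ahler structure, and integrating $\nabla\omega_i=0$ from infinity gives $\omega_i=\omega^0_i+O(r^{-4})$.

Let $\xi^0$ generate a circle in $SU(2)$ which contains $\Gamma$, with $|\xi^0|=r$. Then $\iota_{\xi^0}\omega_i^0=du_i^0$ for $\Gamma$-invariant harmonic quadratic polynomials $u^0_i$. Correct these to harmonic functions $u_i$ on $Y$, and define $\xi_i$ by $\iota_{\xi_i}\omega_i=du_i$. The three vector fields $\xi_i$ are harmonic, and each is $\xi^0+O(r^{-2})$. So they are all equal to one field $\xi$. It preserves every $\omega_i$, hence it is a Killing field and $\nabla\xi$ is anti-self-dual. In particular
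\begin{equation}\label{conformal}
|\nabla_w\xi|^2=\tfrac14|\nabla\xi|^2|w|^2\quad\text{for all vectors }w,
\end{equation}
and $\xi$ has finitely many zeros. These include all singular points of $Y$, since the local groups fix no nonzero vector.

For $f=|\xi|^2$ we have $\Delta f=2|\nabla\xi|^2$ and $|\nabla f|^2=4|\nabla_\xi\xi|^2=f|\nabla\xi|^2$. Thus $1/f$ is harmonic where $f>0$.

Suppose $Rm(q)=0$, and let $d$ be the distance from $q$. In normal coordinates at $q$ the field $\xi$ is linear and the metric is $\delta+O(d^3)$. After multiplying $\xi$ by a constant, (\ref{conformal}) gives $f=d^2(1+O(d^3))$. So
\[
\phi=\frac1f-\frac1{d^2}
\]
tends to zero at $q$. It also tends to zero at infinity, and to $+\infty$ at any other zero of $\xi$. By Laplacian comparison it is superharmonic away from the zeros of $\xi$. Hence $\phi\ge0$.

Being bounded near $q$, the function $\phi$ is superharmonic across $q$ in the orbifold chart, and it vanishes there. The strong maximum principle gives $\phi\equiv0$. Then $d^2=f$ is smooth and $\Delta d^2=8$. Integrating over balls about $q$ shows that $v$ is constant, a contradiction.
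\end{proof}

\begin{proof}[Proof of Theorem \ref{cubic}]
Up to a linear change of coordinates, the cubics whose only singularity is one node are the surfaces
\[
X_F=\{w(x^2+y^2+z^2)+F(x,y,z)=0\},
\]
where $F$ is a cubic form with six distinct zeros on the conic $x^2+y^2+z^2=0$. These $F$ form a Zariski open, hence connected, subset of a complex vector space. Let $\mu(F)$ be the least eigenvalue of $\cR$ at the node. By Theorem \ref{OSS} and Lemma \ref{node}, $\mu$ is continuous. It suffices to show that $\mu$ takes the value $0$ and is unbounded below.

On a K\"ahler surface with $Ric=g$, the eigenvalues of $\cR$ on $\Lambda^+$ are $1,0,0$. Take $F=xyz$. The cyclic permutations and the even sign changes of $(x,y,z)$ generate a group of automorphisms of $X_F$, and these are isometries by uniqueness. The group acts irreducibly on the Zariski tangent space $\CC^3$ at the node. In terms of the lifted action on the orbifold chart $\CC^2$, this space is $\operatorname{Sym}^2\CC^2$, and $\Lambda^-\otimes\CC$ is its twist by a character. So the action on $\Lambda^-$ is irreducible, and $\cR=\frac13\mathrm{Id}$ on $\Lambda^-$ at the node. Thus $\mu(xyz)=0$.

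Next consider
\[
X_j=\{w(xy-c_jz^2)+z^3+c_j(x^3+y^3)=0\},\qquad c_j\searrow0 .
\]
Parametrize the conic $xy=c_jz^2$ by $(x,y,z)=(c_j^{1/2}u_0^2,c_j^{1/2}u_1^2,u_0u_1)$. The cubic form restricts to $u_0^3u_1^3+c_j^{5/2}(u_0^6+u_1^6)$, which has distinct zeros for small $c_j$. So the only singularity of $X_j$ is a node $p_j$.

By Theorem \ref{OSS}, a subsequence of $(X_j,p_j)$ converges to $(X_0,p_0)$ for some $p_0$. Since $v_j\le1/2$, the point $p_0$ is singular, and $v_0(0+)=1/3$. Choose $s_j$ with $v_j(s_j)=2/5$. Then $s_j\to0$, because $v_0\le1/3$. Let $(Y,q)$ be a limit of $(X_j,s_j^{-2}g_j,p_j)$. By monotonicity and volume convergence,
\[
1/3\le v_Y\le1/2,\qquad v_Y(1)=2/5 .
\]
The limits of $v_Y$ at zero and at infinity are reciprocals of integers. So $q$ has group $\{\pm1\}$, and the group $\Gamma$ at infinity has order three.

Up to conjugacy there are two subgroups of $U(2)$ of order three which act freely on $S^3$. One lies in $SU(2)$ and acts trivially on $\Lambda^+$. The other consists of scalars and does not act trivially on $\Lambda^+$. So the two cones are not isometric as oriented spaces. If $C$ is large, then for large $j$ statement (A) applies to $X_j$ at every radius $s\in[Cs_j,1/C]$. By continuity in $s$, the same cone occurs at all these radii. At $s=1/C$ it is the tangent cone of $X_0$ at $p_0$, and at $s=Cs_j$ it is the cone of $Y$ at infinity. Hence $\Gamma\subset SU(2)$.

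By Lemma \ref{nonzero}, the curvature operator of $Y$ at $q$ is nonzero. It is trace-free, so its least eigenvalue is some $-c<0$. By Lemma \ref{node}, the least eigenvalue of $X_j$ at $p_j$ is $(-c+o(1))s_j^{-2}$, which tends to $-\infty$.
\end{proof}

%---------------------------------------------------------------
\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
Take the cubic $X$ of Theorem \ref{cubic} with $\beta=\alpha-1$, and apply Theorem \ref{glue}. This gives a flow with properties (i)--(iii). It remains to identify the manifold $M$.

The minimal resolution of $X$ is the blow-up of $\CP^2$ at six points of a conic, and the curve over the node is the proper transform of the conic. The five lines joining the first point to the others become disjoint $(-1)$-curves which miss this curve. Contracting them gives the Hirzebruch surface $\mathbb F_2$ with its negative section. So the complement of a small ball about $p$ in $X$ is $\mathcal D\#5\overline{\CP}{}^2$, where $\mathcal D$ is the disk bundle over $S^2$ with Euler number $+2$.

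In the complex orientation $\cR\ge0$ on $\Lambda^+$, so the eigenvectors of $-\beta$ are anti-self-dual. The sphere which replaces $p$ therefore has self-intersection $+2$ in this orientation, and
\[
M=(\mathcal D\cup_{\RP^3}\mathcal D)\#5\overline{\CP}{}^2 .
\]
Every diffeomorphism of $\RP^3$ is isotopic to the identity or to a reflection, so we may take the gluing to be equivariant for a two-torus. Then $\mathcal D\cup\mathcal D$ is a simply connected four-manifold with an effective torus action, Euler characteristic $4$ and signature $2$. By the classification of Orlik and Raymond \cite{OR}, it is diffeomorphic to $2\CP^2$.
\end{proof}

\end{document}
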